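\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\DeclareMathOperator{\supp}{supp}

\title{Connectedness of intersections\\ of positive closed currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T_1,\dots,T_p$ be positive closed $(1,1)$-currents with bounded potentials on a compact K\"ahler manifold $X$. We show that the support of $T_1\wedge\dots\wedge T_p$ is connected and that its neighborhoods carry the fundamental group of $X$, under a condition on the classes which holds for K\"ahler classes when $p<\dim X$. This gives a Fulton--Hansen theorem for such supports. In particular, the Julia sets of order $p<n$ of an endomorphism of $\P^n$ are all connected.
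\end{abstract}

\section{Introduction}

Consider a connected compact K\"ahler manifold $X$ of dimension $n$ and positive closed $(1,1)$-currents $T_1,\dots,T_p$ on $X$ with bounded local potentials. Their wedge product, defined by Bedford and Taylor \cite{BT}, is the analytic counterpart of a complete intersection. In projective space, a complete intersection of positive dimension is connected. This is the first case of the connectedness theorem of Fulton and Hansen \cite{FH}, see also \cite{FL}. We ask whether the support of $T_1\wedge\dots\wedge T_p$ has the same property.

The question arises in complex dynamics. An endomorphism $f$ of $\P^n$ of algebraic degree at least $2$ has a Green current $T$ with continuous potentials, and its Julia set of order $p$ is $J_p(f)=\supp T^p$. Forn{\ae}ss and Sibony proved that $J_p(f)$ is connected when $2p\le n$, see \cite{FS,DS}. In that range, every positive closed $(p,p)$-current on $\P^n$ has connected support. This is false for larger $p$, as two skew lines in $\P^3$ show. To our knowledge, the range $n/2<p<n$ has remained open, already for $J_2(f)$ in $\P^3$. Approximation by algebraic complete intersections does not settle it, because the part which joins two pieces can disappear in the limit. Our main result covers all $p<n$. We write $\{T\}$ for the cohomology class of $T$.

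\begin{theorem}\label{th_main}
Let $X$ and $T_1,\dots,T_p$ be as above. Assume that
\begin{equation}\label{eq_hyp}
\{T_1\}\cdots\{T_p\}\cdot\{T_j\}\neq0\quad\text{for } j=1,\dots,p.
\end{equation}
Then the support $K$ of $T_1\wedge\dots\wedge T_p$ is connected. Moreover, $\pi_1(U)\to\pi_1(X)$ is surjective for every connected open set $U$ containing $K$.
\end{theorem}

Condition (\ref{eq_hyp}) cannot be dropped: take $p=1$ and pull back to $\P^1\times\P^{n-1}$ a smooth measure on $\P^1$ with disconnected support.

By a \emph{complete intersection current of dimension $d$} on $\P^n$ we mean a current $[V]\wedge T_1\wedge\dots\wedge T_p$, $p\ge0$, where $V$ is an irreducible subvariety of dimension $d+p$ and the $T_j$ are non-zero positive closed $(1,1)$-currents with bounded potentials.

\begin{corollary}\label{co_FH}
Let $R$ and $R'$ be complete intersection currents on $\P^n$ of dimensions $d\ge1$ and $d'$. The following sets are non-empty and connected:
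\begin{enumerate}
\item[(a)] $\supp R\cap L$, if $L$ is the zero set of fewer than $d$ homogeneous polynomials of positive degree;
\item[(b)] $\supp R\cap\supp R'$, if $d+d'>n$;
\item[(c)] $\supp R\setminus F$, if $F$ is closed and has zero Hausdorff measure of dimension $2d-2$.
\end{enumerate}
\end{corollary}

For $R=[V]$ and $R'=[V']$, statement (b) is the theorem of Fulton and Hansen on $V\cap V'$. For powers of Green currents we obtain the following.

\begin{corollary}
Let $f$ and $g$ be endomorphisms of $\P^n$ of algebraic degree at least $2$. Then $J_p(f)$ is connected for every $p<n$. So are $J_p(f)\cap J_q(g)$ for $p+q<n$, and $J_p(f)\cap V$ for every irreducible subvariety $V$ with $\dim V>p$.
\end{corollary}

The range of $p$ is optimal, since $J_n$ is a Cantor set for the map $(z_1^2+c,\dots,z_n^2+c)$ with $|c|$ large. We do not treat unbounded potentials or higher homotopy groups.

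For K\"ahler classes, the proof also gives a Poincar\'e inequality on the wedge product, see Proposition \ref{pr_poincare}. The closest earlier results of this kind are the uniform Green function and Sobolev estimates of Guo--Phong--Song--Sturm, Guedj--T\^o and Vu \cite{GPSS,GT,Vu}. They concern a single K\"ahler metric whose volume form satisfies an integrability condition. Here the factors may differ, and only their potentials are controlled.

Section \ref{sec2} contains the tools we need. Theorem \ref{th_main} is proved in Section \ref{sec3} and Corollary \ref{co_FH} in Section \ref{sec4}. Let us describe the argument.

Suppose first that $p=1$ and that $g$ is a smooth function which is locally constant near $K$. Then $gT_1$ is closed, and the Hodge index theorem applied to its class shows that $g$ is constant on $K$. This is the classical argument for nef and big divisors \cite{Ra}. For $p>1$, the current $gT_p$ is no longer closed and has no class. It becomes closed only after multiplication by the other factors.

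We therefore go back to the analytic proof of the index theorem, which combines Alexandrov's pointwise inequality with a Laplace equation, see \cite{Gro}. We replace the solution of that equation by a resolvent. Starting from a function of small energy for $T_1\wedge\dots\wedge T_p$, this produces a function of small energy for $T_1\wedge\dots\wedge T_{p-1}$ which controls the first one. After $p$ steps no current is left, and the ordinary Poincar\'e inequality on $X$ applies. For the fundamental group, we run the same argument on a covering to which $U$ lifts, as in the approach of Napier and Ramachandran to Nori's weak Lefschetz theorem \cite{NR}.

\section{Wedge products and energy}\label{sec2}

Write $T_j=\theta_j+dd^cu_j$, where $\theta_j$ is a smooth closed form and $u_j\ge0$ is a bounded quasi-p.s.h.\ function. Fix a K\"ahler form $\omega$ with $\theta_j\le\omega/2$ for all $j$. The $u_j$ have zero Lelong numbers. By Demailly's regularization theorem \cite{De}, see also \cite{BK}, there are smooth functions $v_{j,k}$ decreasing to $u_j$ and numbers $\delta_k\le1/2$ decreasing to $0$ such that
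$$A_{j,k}=\theta_j+\delta_k\omega+dd^cv_{j,k}$$
are K\"ahler forms. After discarding the first terms, we have
\begin{equation}\label{eq_reg}
0\le v_{j,k}\le M,\qquad 0<A_{j,k}\le\omega+dd^cv_{j,k},
\end{equation}
where $M=1+\max_j\sup u_j$. By the continuity theorem for decreasing sequences \cite{BT}, products of the $A_{j,k}$ converge weakly to the corresponding products of the $T_j$. The limit currents have no mass on proper analytic sets.

Let $\pi:Y\to X$ be a connected covering, possibly $X$ itself. We keep the same notation for a form on $X$ and its pull-back. Let $W(Y)$ be the Sobolev space of real $L^2$ functions with gradient in $L^2$. Since lifted metrics are complete, smooth functions with compact support are dense in $W(Y)$. For $g\ge0$ on $Y$, denote by $\pi_*g$ the sum of $g$ along the fibers. If $S$ is a smooth positive closed $(n-1,n-1)$-form on $X$, put
$$E_S(g,h)=\int_Ydg\wedge d^ch\wedge S,\qquad E_S(g)=E_S(g,g).$$
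This is a non-negative symmetric bilinear form on $W(Y)$. The norm of $L^2(Y,\mu)$ is denoted by $\|\cdot\|_\mu$.

The next lemma is an inequality of Chern--Levine--Nirenberg type.

\begin{lemma}
Let $A$ be one of the forms $A_{j,k}$. For $g\in W(Y)$, we have
\begin{equation}\label{eq_cln}
\int_Yg^2A\wedge S\le C\Big(\int_Yg^2\omega\wedge S+E_S(g)\Big).
\end{equation}
If $\theta_j\ge\delta\omega$ with $\delta>0$, we also have
\begin{equation}\label{eq_cln2}
\int_Yg^2\omega\wedge S\le C\Big(\int_Yg^2A\wedge S+E_S(g)\Big).
\end{equation}
The constants depend only on $M$ and, in the second case, on $\delta$.
\end{lemma}

\begin{proof}
We can take $g$ smooth with compact support. Put $v=v_{j,k}$ and
$$N=\int_Yg^2\omega\wedge S,\qquad E=E_S(g),\qquad D=\int_Yg^2dv\wedge d^cv\wedge S.$$
By (\ref{eq_reg}), we have $dv\wedge d^cv\le dd^c(v^2/2)+M\omega$. Stokes' formula and the Cauchy--Schwarz inequality give
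$$D\le MN-2\int_Ygv\,dg\wedge d^cv\wedge S\le MN+2M\sqrt{DE}.$$
Hence $D\le2MN+4M^2E$. It follows that for every $\eta>0$,
$$\Big|\int_Yg^2dd^cv\wedge S\Big|\le2\sqrt{DE}\le\eta N+2M(\eta+\eta^{-1})E.$$
To get (\ref{eq_cln}), use $A\le\omega+dd^cv$ and $\eta=1$. To get (\ref{eq_cln2}), use $\delta\omega\le A-dd^cv$ and $\eta=\delta/2$.
\end{proof}

We recall two classical facts. Let $B$ be a K\"ahler form on $X$, let $R$ be a product of $n-2$ K\"ahler forms, and put $\nu=B^2\wedge R$. Alexandrov's inequality for mixed discriminants \cite[Sect.~5.5]{Sc} says that every real $(1,1)$-form $\beta$ satisfies, at each point,
\begin{equation}\label{eq_alex}
\beta^2\wedge R\le\Big(\frac{\beta\wedge B\wedge R}{\nu}\Big)^2\nu.
\end{equation}

Next, define
$$\Delta\varphi=\frac{dd^c\varphi\wedge B\wedge R}{\nu}.$$
The form $B\wedge R$ is closed and positive definite. So $\Delta$ is the Laplacian of a complete weighted Riemannian structure on $Y$, with measure $\nu$ and Dirichlet form $E_{B\wedge R}$. It is therefore essentially self-adjoint on smooth functions with compact support. For $\epsilon>0$, the resolvent $(\epsilon-\Delta)^{-1}$ preserves positivity. It is also minimal: if $\psi\ge0$ is in $L^2$ and $w\ge0$ is smooth with $(\epsilon-\Delta)w\ge\psi$, then $w\ge(\epsilon-\Delta)^{-1}\psi$. See \cite[Chap.~5 and 11]{Gri}.

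\section{Removing a factor from the product}\label{sec3}

The following lemma is the main step.

\begin{lemma}\label{le_key}
Let $A$ be a K\"ahler form and $R$ a product of $n-2$ K\"ahler forms on $X$. Put
$$B=A+\omega,\qquad\nu=B^2\wedge R,\qquad\sigma=A\wedge B\wedge R.$$
For every $g\in W(Y)$ and $\epsilon>0$, there is $g'\in W(Y)$ such that
\begin{align}
E_{B\wedge R}(g')&\le\epsilon\|g\|_\sigma^2,\label{eq_key1}\\
\int_Yg^2A^2\wedge R&\le\|g'\|_\nu^2+2\epsilon^{-1/2}\|g\|_\sigma\,E_{A\wedge R}(g)^{1/2}.\label{eq_key2}
\end{align}
If $\pi_*|g|\le a$ for a constant $a$, then $\pi_*|g'|\le a$. If $Y=X$, then $\int g'\nu=\int g\sigma$.
\end{lemma}

\begin{proof}
The function $\tau=\sigma/\nu$ takes values in $[0,1]$, so $\|\tau g\|_\nu\le\|g\|_\sigma$. Let $\varphi$ be smooth with compact support. Apply (\ref{eq_alex}) to $\beta=gA+dd^c\varphi$ and integrate. Since $A$ and $R$ are closed, Stokes' formula gives
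\begin{equation}\label{eq_index}
\int_Yg^2A^2\wedge R-2E_{A\wedge R}(g,\varphi)\le\|\tau g+\Delta\varphi\|_\nu^2.
\end{equation}
Both sides are continuous in $\varphi$ for the graph norm of $\Delta$, because $E_{A\wedge R}\le E_{B\wedge R}$. Hence (\ref{eq_index}) holds on the whole domain of $\Delta$. We choose
$$\varphi=(\epsilon-\Delta)^{-1}(\tau g),\qquad g'=\epsilon\varphi=\tau g+\Delta\varphi.$$
Then $\|\varphi\|_\nu\le\epsilon^{-1}\|g\|_\sigma$ and
$$E_{B\wedge R}(\varphi)\le\int_Y\varphi\,\tau g\,\nu\le\epsilon^{-1}\|g\|_\sigma^2.$$
This is (\ref{eq_key1}). Together with (\ref{eq_index}) and the Cauchy--Schwarz inequality, it gives (\ref{eq_key2}). If $Y=X$, then $\int(\Delta\varphi)\nu=0$, which gives the last assertion.

Assume now that $\pi_*|g|\le a$, and put $P=\epsilon(\epsilon-\Delta)^{-1}$. Let $\psi\ge0$ be smooth on $X$, and let $w\ge0$ be the solution of $(\epsilon-\Delta)w=\epsilon\psi$ on $X$. If $\psi'$ has compact support in $Y$ and $0\le\psi'\le\pi^*\psi$, then $P\psi'\le\pi^*w$ by minimality. As $P$ is symmetric and preserves positivity,
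$$\int_Y|g'|\psi'\nu\le\int_Y|g|(P\psi')\nu\le a\int_Xw\nu=a\int_X\psi\nu.$$
Letting $\psi'$ increase to $\pi^*\psi$, we get $\pi_*|g'|\le a$ almost everywhere.
\end{proof}

From now on, assume (\ref{eq_hyp}). In particular, $p\le n-1$. All forms and functions below depend on the index $k$ of Section \ref{sec2}. We omit this index, take limits as $k\to\infty$, and use $C$ for constants independent of $k$. For $0\le j\le p$, put
$$S_j=A_1\wedge\dots\wedge A_j\wedge\omega^{n-j-1},\qquad\mu_j=\omega\wedge S_j,\qquad E_j=E_{S_j}.$$
To pass from $j-1$ to $j$, we use Lemma \ref{le_key} and its notation with
$$A=A_j,\qquad R=A_1\wedge\dots\wedge A_{j-1}\wedge\omega^{n-j-1}.$$
Thus $A\wedge R=S_j$ and $\omega\wedge R=S_{j-1}$, so that
$$E_{B\wedge R}=E_j+E_{j-1},\qquad\sigma=A^2\wedge R+\mu_j.$$
Apply (\ref{eq_cln}) first with $S=B\wedge R$ and then with $S=\omega\wedge R$. We obtain
\begin{equation}\label{eq_nu}
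\|h\|_\nu^2\le C\big(\|h\|_{\mu_{j-1}}^2+E_{B\wedge R}(h)\big)
\end{equation}
for $h\in W(Y)$. With $S=A\wedge R$, we obtain
\begin{equation}\label{eq_sigma}
\|h\|_\sigma^2\le C\big(\|h\|_{\mu_j}^2+E_j(h)\big).
\end{equation}
The masses of all these measures on $X$ are computed in cohomology, so they are bounded. By (\ref{eq_hyp}), the positive current $T_1\wedge\dots\wedge T_j\wedge T_j$ has a non-zero class, hence positive mass. Therefore
\begin{equation}\label{eq_mass}
\int_XA^2\wedge R\ge1/C.
\end{equation}

\begin{proposition}\label{pr_compact}
Let $0\le j\le p$. Let $h=h_k\in W(X)$ be uniformly bounded functions with $E_j(h)\to0$. Then there are constants $c=c_k$ such that $\|h-c\|_{\mu_j}\to0$.
\end{proposition}

\begin{proof}
For $j=0$, this follows from the Poincar\'e inequality on $(X,\omega)$. Assume the statement for $j-1$. We claim that if $g\in W(X)$ is uniformly bounded, $E_j(g)\to0$ and $\int g\sigma=0$, then
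\begin{equation}\label{eq_claim}
\int_Xg^2A^2\wedge R\to0.
\end{equation}
Indeed, apply Lemma \ref{le_key} with $\epsilon=E_j(g)^{1/2}+1/k$. The functions $g'$ are uniformly bounded, and $E_{B\wedge R}(g')\to0$ by (\ref{eq_key1}). In particular $E_{j-1}(g')\to0$. The induction hypothesis and (\ref{eq_nu}) give constants $c'$ with $\|g'-c'\|_\nu\to0$. Since $\int g'\nu=0$, we have $\|g'\|_\nu\le\|g'-c'\|_\nu$. So both terms on the right-hand side of (\ref{eq_key2}) tend to $0$, which proves the claim.

Let $c$ be the mean of $h$ with respect to $\sigma$, put $g=h-c$, and let $b$ be the mean of $g^2$ with respect to $\sigma$. The claim applies both to $g$ and to $g^2-b$. Hence
$$b\int_XA^2\wedge R=\int_Xg^2A^2\wedge R-\int_X(g^2-b)A^2\wedge R\to0.$$
By (\ref{eq_mass}), $b\to0$. Since $\|h-c\|_{\mu_j}^2\le b\,\sigma(X)$, the result follows.
\end{proof}

\begin{proposition}\label{pr_cover}
Assume that $Y$ is not compact and let $0\le j\le p$. Let $h=h_k\in W(Y)$ satisfy $\pi_*|h|\le1$ and $E_j(h)\to0$. Then $\|h\|_{\mu_j}\to0$.
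\end{proposition}

\begin{proof}
We begin with $j=0$. Cover $X$ by finitely many small geodesically convex balls. Their lifts cover $Y$ with bounded multiplicity. They are the vertices of an infinite connected graph, in which two lifts are adjacent when they meet. Let $m(V)$ be the mean of $h$ on the lift $V$. The Poincar\'e inequality on balls and the bound on $\pi_*|h|$ give
$$\sum_V\int_V|h-m(V)|^2\omega^n\le CE_0(h),\qquad\sum_V|m(V)|\le C.$$
The non-empty intersections of two lifts have volume bounded from below. So the first inequality implies $|m(V)-m(V')|\le CE_0(h)^{1/2}$ for adjacent $V$ and $V'$. For each integer $\ell$, there are at least $\ell$ vertices within distance $\ell$ of $V$. Therefore
$$\sup_V|m(V)|\le C/\ell+C\ell E_0(h)^{1/2}.$$
As $\ell$ is arbitrary, this supremum tends to $0$. We conclude that
$$\|h\|_{\mu_0}^2\le CE_0(h)+C\sum_Vm(V)^2\to0.$$

Assume now the statement for $j-1$, and put $N=\pi_*(h^2)$. We have $0\le N\le1$, so $\|h\|_\sigma$ is bounded. Apply Lemma \ref{le_key} to $g=h$ with $\epsilon=E_j(h)^{1/2}+1/k$. Then $\pi_*|g'|\le1$ and $E_{B\wedge R}(g')\to0$. By the induction hypothesis and (\ref{eq_nu}), $\|g'\|_\nu\to0$. So (\ref{eq_key2}) yields
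\begin{equation}\label{eq_N}
\int_XN\,A^2\wedge R\to0.
\end{equation}
The Cauchy--Schwarz inequality along the fibers shows that $N\in W(X)$ and $E_j(N)\le4E_j(h)$. Proposition \ref{pr_compact} and (\ref{eq_sigma}) give constants $c$ with $\|N-c\|_\sigma\to0$ on $X$. By (\ref{eq_N}) and (\ref{eq_mass}), $c\to0$. Hence $\|h\|_{\mu_j}^2=\int_XN\mu_j\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
The measures $\mu_p$ converge weakly to
$$\mu=T_1\wedge\dots\wedge T_p\wedge\omega^{n-p}.$$
This measure is non-zero and its support is $K$. Let $\chi:X\to[0,1]$ be smooth and locally constant near $K$. Then
$$E_p(\chi)\to\int_Xd\chi\wedge d^c\chi\wedge T_1\wedge\dots\wedge T_p\wedge\omega^{n-p-1}=0.$$
Apply Proposition \ref{pr_compact} to $h=\chi$. The constants $c$ can be taken in $[0,1]$. Passing to a subsequence, we see that $\chi$ is constant $\mu$-almost everywhere, hence on $K$. So $K$ is connected.

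Let $\pi:Y\to X$ be the covering associated with the image of $\pi_1(U)$. Some component $U_0$ of $\pi^{-1}(U)$ is mapped isomorphically onto $U$. Choose $\chi$ with compact support in $U$ and equal to $1$ near $K$. Define $h=\chi\circ\pi$ on $U_0$ and $h=0$ elsewhere. Then $\pi_*|h|\le1$ and $E_p(h)\to0$, whereas $\|h\|_{\mu_p}^2\to\mu(X)>0$. By Proposition \ref{pr_cover}, $Y$ is compact.

The first part of the theorem now applies to the currents $\pi^*T_j$ and shows that $\pi^{-1}(K)$ is connected. This set meets $U_0$, so it is contained in $U_0$. Thus $\pi$ has degree $1$, which is the required surjectivity.
\end{proof}

For K\"ahler classes, the same induction is quantitative.

\begin{proposition}\label{pr_poincare}
Let $T_j=\theta_j+dd^cu_j$, $1\le j\le n$, be positive closed currents, where the $\theta_j$ are K\"ahler forms and the $u_j$ are bounded. Then every smooth real function $h$ on $X$ satisfies
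$$\inf_{c\in\R}\int_X(h-c)^2\,T_1\wedge\dots\wedge T_n\le C\int_Xdh\wedge d^ch\wedge T_1\wedge\dots\wedge T_{n-1}.$$
The constant $C$ depends only on $X$, the $\theta_j$ and a bound for the oscillations of the $u_j$.
\end{proposition}

\begin{proof}
Take $p=n-1$. We show by induction on $j$ that $\inf_c\|h-c\|_{\mu_j}^2\le CE_j(h)$ on $W(X)$. The case $j=0$ is classical. For the inductive step, choose $c$ so that $g=h-c$ satisfies $\int g\sigma=0$, and let $g'$ be given by Lemma \ref{le_key}. Since $\int g'\nu=0$, the induction hypothesis, (\ref{eq_nu}) and (\ref{eq_key1}) imply
$$\|g'\|_\nu^2\le CE_{B\wedge R}(g')\le C\epsilon\|g\|_\sigma^2.$$
Using (\ref{eq_cln2}) with $S=A\wedge R$, and then (\ref{eq_key2}), we get
$$\|g\|_\sigma^2\le C\big(\epsilon\|g\|_\sigma^2+\epsilon^{-1/2}\|g\|_\sigma E_j(g)^{1/2}+E_j(g)\big),$$
with $C$ independent of $\epsilon$. For a fixed small $\epsilon$, this gives $\|g\|_\sigma^2\le CE_j(g)$ and completes the induction. By (\ref{eq_cln}), we can then replace $\mu_{n-1}$ by $A_n\wedge S_{n-1}$. It remains to let $k\to\infty$.
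\end{proof}

\section{Currents on projective space}\label{sec4}

\begin{lemma}\label{le_V}
A complete intersection current $R=[V]\wedge T_1\wedge\dots\wedge T_p$ of positive dimension has non-empty connected support.
\end{lemma}

\begin{proof}
This is clear for $p=0$. Otherwise, let $\rho:X\to V$ be a resolution with $X$ projective, and put $S=\rho^*T_1\wedge\dots\wedge\rho^*T_p$. The classes $\{\rho^*T_j\}$ are positive multiples of the pulled-back hyperplane class. Since $\dim V>p$, they satisfy (\ref{eq_hyp}), so $\supp S$ is non-empty and connected.

We have $R=\rho_*S$, as one sees by regularizing the potentials. The current $S$ has no mass on the exceptional set of $\rho$. Therefore $\supp R=\rho(\supp S)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co_FH}]
(a) Let $L$ be the zero set of $P_1,\dots,P_s$, where $P_i$ has degree $e_i$ and $s<d$. For $\epsilon>0$, define in homogeneous coordinates
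$$H_i=dd^c\max\big(e_i^{-1}\log|P_i(z)|,\ \log(\epsilon\|z\|)\big).$$
This current has continuous potentials and is supported in $\{|P_i|^{1/e_i}\le\epsilon\|z\|\}$. It equals the Fubini--Study form near $L$. By Lemma \ref{le_V}, the set
$$K_\epsilon=\supp(R\wedge H_1\wedge\dots\wedge H_s)$$
is non-empty and connected. It contains $\supp R\cap L$, and it is contained in any given neighborhood of this compact set when $\epsilon$ is small. This proves (a).

(b) We use Deligne's reduction of the diagonal to a linear subspace, see \cite{FL}. Write
$$R=[V]\wedge T_1\wedge\dots\wedge T_p,\qquad R'=[V']\wedge T'_1\wedge\dots\wedge T'_q,$$
where we can assume that the $T_i$ and $T'_j$ lie in the hyperplane class. Their lifts to $\C^{n+1}$ have log-homogeneous p.s.h.\ potentials $G_i$ and $G'_j$, which differ from $\log\|\cdot\|$ by bounded functions.

In $\P^{2n+1}$, with coordinates $[x:y]$, let $Z$ be the projectivization of the product of the affine cones over $V$ and $V'$. It is irreducible of dimension $\dim V+\dim V'+1$. Let $\widetilde R$ be the product of $[Z]$ with the currents
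$$dd^c\max\big(G_i(x),\log\|(x,y)\|-t\big),\qquad dd^c\max\big(G'_j(y),\log\|(x,y)\|-t\big).$$
It is a complete intersection current of dimension $d+d'+1$.

Put $L=\{x=y\}$. For $t$ large, the above maxima equal $G_i(x)$ and $G'_j(y)$ near $L$. There, the lift of $\widetilde R$ to $\C^{2n+2}\setminus\{0\}$ is the tensor product of the lifts of $R$ and $R'$. The support of a tensor product is the product of the supports. So the map $[x]\mapsto[x:x]$ identifies $\supp R\cap\supp R'$ with $\supp\widetilde R\cap L$. As $L$ is defined by $n+1<d+d'+1$ equations, we conclude by (a).

(c) If $d=1$, then $F$ is empty. Assume $d\ge2$. Fix two points $a,b\in\P^n\setminus F$, and let $Q$ be the vector space of $(d-1)$-tuples of quadratic forms vanishing at $a$ and $b$. Denote its real dimension by $m$. Every point of $F$ lies outside some quadric through $a$ and $b$. Hence
$$\{(x,q)\in F\times Q:\ q(x)=0\}$$
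is the restriction to $F$ of a smooth vector bundle of real rank $m-(2d-2)$. Its $m$-dimensional Hausdorff measure is zero, so it does not project onto $Q$.

We can therefore choose $q\in Q$ whose zero set $L$ avoids $F$. By (a), $\supp R\cap L$ is a non-empty connected subset of $\supp R\setminus F$. When $a$ and $b$ belong to $\supp R$, this subset contains both of them. Since they are arbitrary, (c) follows.
\end{proof}

\end{document}
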